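# The minimax rate for estimating the spectrum of a covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the eigenvalues of a $d\times d$ covariance matrix $\Sigma\preceq I$ can be estimated from $n$ samples. In Wasserstein-1 distance between spectral distributions, the minimax risk is of order
$$\frac{\log(1+\sqrt{d/n})}{\log(1+d)}$$
for all $n,d\ge1$. We also find the minimax risk in every Wasserstein-$p$ distance, $1\le p\le\infty$, with constants independent of $p$. The lower bound holds for Gaussian data, and the upper bound needs only a fourth-moment condition.

## 1. Introduction

### 1.1 Results

Let $X_1,\dots,X_n$ be i.i.d. centered vectors in $\mathbb R^d$ with covariance $\Sigma\preceq I$. Let $\lambda=(\lambda_1\le\dots\le\lambda_d)$ be the eigenvalues of $\Sigma$, and let $\mu_\lambda=d^{-1}\sum_i\delta_{\lambda_i}$ be the population spectral distribution. The loss of a sorted estimate $\hat\lambda$ is
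$$|\hat\lambda-\lambda|_p=\Big(\frac1d\sum_{i=1}^d|\hat\lambda_i-\lambda_i|^p\Big)^{1/p}=W_p(\mu_{\hat\lambda},\mu_\lambda),$$
with the maximum in place of the average when $p=\infty$.

For $K\ge2$, let $\mathcal P_K$ be the class of centered laws with $\Sigma\preceq I$ and
$$\operatorname{Var}(X^\top HX)\le K\|H\|_F^2\qquad\text{for all real symmetric }H.$$
The class $\mathcal G=\{N(0,\Sigma):\Sigma\preceq I\}$ lies in $\mathcal P_2$. If $X=BZ$, where $\|B\|\le1$ and $Z$ has independent standardized coordinates with fourth moments at most $\beta$, one can take $K=\max(2,\beta-1)$.

Define
$$\psi_p(n,d)=\min\Big\{1,\ \sqrt{\frac dn},\ p\,\frac{\log(1+\sqrt{d/n})}{\log(1+d)}\Big\}.$$

**Theorem 1.** *There are an absolute constant $c>0$ and a constant $C_K$ depending only on $K$ such that, for all $n,d\ge1$ and all $p\in[1,\infty]$,*
$$c\,\psi_p(n,d)\le\inf_{\hat\lambda}\sup_{\mathcal G}\mathbb E|\hat\lambda-\lambda|_p\le\inf_{\hat\lambda}\sup_{\mathcal P_K}\mathbb E|\hat\lambda-\lambda|_p\le C_K\,\psi_p(n,d).$$

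For fixed $p<\infty$ and $d\geq 2$, this has the following consequences.

- When $n\asymp d$, the minimax rate is $1/\log d$.
- As $d\to\infty$, uniformly consistent estimation is possible if and only if $n\ge d^{1-o(1)}$.
- For every $n\ge d$, the rate is $\sqrt{d/n}/\log d$. This beats the sample eigenvalues by a factor $\log d$, however large $n$ is.
- The sample complexity for risk $\varepsilon$ is $\Theta\big(d/(\varepsilon\log d)^2\big)$ when $\varepsilon\le c/\log d$. It is $d^{1-\Theta(\varepsilon)}$ when $C/\log d\le\varepsilon\le c$.

If $p$ grows with $d$ and $n\ge d$, the gain over $\sqrt{d/n}$ disappears when $p$ reaches order $\log d$.

**Theorem 2.** *The upper bound is attained by a deterministic polynomial-time estimator over $\mathcal P_K$ when $n\le d$, and by a randomized polynomial-time estimator over $\mathcal G$ when $n\ge d$.*

Here polynomial time means $\operatorname{poly}(n,d)$ real-number operations, eigenvalue computations, and linear programs of polynomial size.

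### 1.2 Previous work

For Gaussian data and $n\ge d$, the sample eigenvalues have worst-case risk of order $\sqrt{d/n}$, so they are inconsistent when $n\asymp d$. El Karoui [2] and Ledoit and Wolf [3] gave consistent estimators in that regime by inverting the Marchenko–Pastur equation. Tarrago [4] reduced unitarily invariant models to classical deconvolution by a Cauchy law, for which rates are logarithmic. Koltchinskii [5] and Deitmar [6] obtained rates for smooth linear statistics of the spectrum.

The best general finite-sample bound I know of is due to Kong and Valiant [7]. In the model $X=BZ$ with i.i.d. coordinates, they proved that for every $k$ some estimator satisfies
$$\mathbb E|\hat\lambda-\lambda|_1\lesssim(6k)^{3k+1}\beta^{k/2}\Big(\frac{d^{k/2-1}}{n^{k/2}}+\frac{1+d^{1/4-1/(2k)}}{\sqrt n}\Big)+\frac1k+\frac1d .$$
This gives consistency for $n\ge d^{1-o(1)}$, and the rate $\log\log d/\log d$ for $n\asymp d$.

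The known lower bounds concern other tasks: multiplicative estimation of a single moment [7, 8], recovery from exact or noisy moments alone [7, 9], and a parametric submodel [10]. Thépaut and Verzelen [11] obtained minimax rates for singular values in the additive Gaussian noise model, and pointed out that the optimality of the rate in [7] had not been assessed. The analogous problem for quantum states was settled in 2026 by Wang [12] and by Bakshi, Singh and Tan [13], following [14, 15].

To my knowledge, the minimax rate for the covariance problem was not known, even for Gaussian data with $n=d$ and $p=1$. Theorem 1 removes the $\log\log d$ from the bound of [7], improves on the sample eigenvalues for all $n\ge d$, and gives matching lower bounds for all $n$, $d$ and $p$.

### 1.3 Method

The plan comes from Lee and Kennedy's analysis of binomial mixtures [1]. They pair each polynomial feature of a latent population with a polynomial statistic of the data, and compute how strongly each degree is attenuated. This one computation gives both bounds. A filtered series inverts the low degrees, and a perturbation confined to high degrees cannot be detected.

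Here the latent population is the set of eigenvalues. The role of their Hahn polynomials is played by the symmetrized trace of a product of independent matrices.

- Applied to the *rows* of the data matrix, this statistic is the unbiased cycle estimator of [7, 8]. We show that using degree $k$ costs only a factor $(1+\sqrt{d/n})^{O(k)}$.
- Applied to the latent Gaussian *columns*, it represents exactly the derivative of the law of the Gram matrix along any path of spectra whose lower moments are constant. This identity gives the lower bound.

Several ingredients are borrowed. The Hoeffding decomposition is used to preserve cancellation between moments in [13]. Moment-preserving paths appear in Yang's sketching lower bound [16], the reduction to Gram matrices in [17], and Chebyshev constructions of moment-matched spectra in [7].

**Notation.** We write $\|\cdot\|$ for the operator norm and $(b)_j=b(b-1)\cdots(b-j+1)$. Put
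$$u=\sqrt{d/n},\qquad\rho=\min(1,u),\qquad\kappa=\frac{\log(1+d)}{\log(1+u)},$$
so that $\psi_p=\min(\rho,p/\kappa)$. We will use
$$\kappa\le2\sqrt n,\qquad \rho/2\le\log(1+u)\le\rho\log\big(e\max(1,u)\big).\tag{1}$$
The first inequality follows from $1+d\le(1+\sqrt d)^2\le(1+u)^{2\sqrt n}$.

## 2. The cycle statistic

Let $A_1,\dots,A_b$ be real symmetric $D\times D$ matrices. Put $U_0=D$ and
$$U_j(A_1,\dots,A_b)=\frac1{(b)_j}\sum_{i_1,\dots,i_j\text{ distinct}}\operatorname{tr}(A_{i_1}\cdots A_{i_j}),\qquad1\le j\le b.$$
For a real polynomial $f(x)=\sum_{j\le b}a_jx^j$, put $U_f=\sum_ja_jU_j$. We say that a random symmetric matrix $A$ has *variance at most $v$* if $\operatorname{Var}\operatorname{tr}(AH)\le v\|H\|_F^2$ for all real symmetric $H$.

Let $(e_a)$ be an orthonormal basis of the real symmetric $D\times D$ matrices. Let $G=\sum_ag_ae_a$, where the $g_a$ are independent standard *complex* Gaussians, with $\mathbb E|g_a|^2=1$. The standard bound on the norm of a Gaussian matrix and Gaussian concentration [18] give
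$$\mathbb P\big(\|G\|>3\sqrt D+t\big)\le e^{-t^2},\qquad t\ge0.\tag{2}$$

**Lemma 3.**

*(a) Let $A_1,\dots,A_b$ be independent, each with mean $\Sigma$ and variance at most $v$. If $\deg f\le b$ and $s^2\ge ev/b$, then*
$$\mathbb EU_f=\operatorname{tr}f(\Sigma),\qquad\operatorname{Var}U_f\le s^2\,\mathbb E\|f'(\Sigma+sG)\|_F^2 .$$

*(b) Let $A_1,\dots,A_m$ be independent and centered, with variances at most $v_1,\dots,v_m$. Then, for an absolute constant $C$,*
$$\mathbb E\,U_m(A_1,\dots,A_m)^2\le\frac{(C(D+m))^m}{m!}\prod_{j=1}^mv_j .$$

*Proof.* Let $\Phi(M)=\operatorname{tr}f(M)$. Write $\nabla^j\Phi(M)$ for its $j$th derivative, a symmetric $j$-linear form, and $\|\cdot\|_{\rm HS}$ for the Euclidean norm of its coefficients in the basis $(e_a)$. We record two facts.

First, suppose $Y_1,\dots,Y_j$ are independent and centered, with variances at most $v_1,\dots,v_j$. The covariance of $Y_1\otimes\dots\otimes Y_j$ is the tensor product of their covariances. Hence
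$$\mathbb E\big(\nabla^j\Phi(M)[Y_1,\dots,Y_j]\big)^2\le v_1\cdots v_j\,\|\nabla^j\Phi(M)\|_{\rm HS}^2.\tag{3}$$

Second, the monomials $g^\alpha$ are orthogonal, with $\mathbb E|g^\alpha|^2=\alpha!$. By Taylor's formula, every polynomial $P$ satisfies
$$\mathbb E|P(M+sG)|^2=\sum_{j\ge0}\frac{s^{2j}}{j!}\|\nabla^jP(M)\|_{\rm HS}^2.$$
Apply this to $P(M)=\partial_a\Phi(M)=\operatorname{tr}(f'(M)e_a)$ and sum over $a$. Since $f'(M+sG)$ is complex symmetric, we get
$$\mathbb E\|f'(M+sG)\|_F^2=\sum_{j\ge1}\frac{s^{2j-2}}{(j-1)!}\|\nabla^j\Phi(M)\|_{\rm HS}^2.\tag{4}$$

(a) Put $Y_i=A_i-\Sigma$. Expanding each monomial of $f$ by multilinearity gives
$$U_f=\Phi(\Sigma)+\sum_{j=1}^b\frac1{(b)_j}\sum_{i_1<\dots<i_j}\nabla^j\Phi(\Sigma)[Y_{i_1},\dots,Y_{i_j}].$$
The terms of the double sum are centered and mutually orthogonal. By (3) and the inequality $(b)_j\ge(b/e)^j$,
$$\operatorname{Var}U_f\le\sum_{j=1}^b\frac{v^j\|\nabla^j\Phi(\Sigma)\|_{\rm HS}^2}{j!\,(b)_j}\le\sum_{j\ge1}\frac{s^{2j}}{j!}\|\nabla^j\Phi(\Sigma)\|_{\rm HS}^2.$$
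Now apply (4).

(b) Take $f(x)=x^m$, so that $U_m=\nabla^m\Phi(0)[A_1,\dots,A_m]/m!$. By (4) with $M=0$ and $s=1$, and then (2),
$$\frac{\|\nabla^m\Phi(0)\|_{\rm HS}^2}{m!}=m\,\mathbb E\|G^{m-1}\|_F^2\le mD\,\mathbb E\|G\|^{2m-2}\le(C(D+m))^m.$$
Now apply (3). ∎

The matrix $\Sigma+sG$ is not normal. To bound polynomials in it we use the theorem of Crouzeix and Palencia [19]: for every complex square matrix $M$ and every polynomial $g$,
$$\|g(M)\|\le(1+\sqrt2)\sup_{\|x\|=1}|g(x^*Mx)|.$$

**Lemma 4.** *Let $0\preceq\Sigma\preceq I$, let $V$ be any complex matrix, and let $g$ be a complex polynomial of degree at most $k$. Then*
$$\|g(\Sigma+V)\|\le3\,(1+7\|V\|)^k\max_{[-3/2,\,3/2]}|g|.$$

*Proof.* Put $\varepsilon=\|V\|$. For a unit vector $x$, the point $z=x^*(\Sigma+V)x$ is within $\varepsilon$ of $[0,1]$. Write $w=2z/3=\cos(a+i\beta)$ with $a,\beta$ real. Bernstein's ellipse inequality gives $|g(z)|\le e^{k|\beta|}\max_{[-3/2,3/2]}|g|$. It remains to show that $e^{|\beta|}\le1+7\varepsilon$.

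If $\varepsilon\le1/4$, then $|\cos a|\le|\operatorname{Re}w|\le5/6$, so $|\sin a|\ge1/2$. Hence $\sinh|\beta|\le2|\operatorname{Im}w|\le4\varepsilon/3$, and $e^{|\beta|}\le1+2\sinh|\beta|\le1+3\varepsilon$.

If $\varepsilon>1/4$, then $e^{|\beta|}\le1+2|w|\le1+\frac43(1+\varepsilon)\le1+7\varepsilon$. ∎

## 3. The upper bound

Constants in this section depend only on $K$. Write $\mu=\mu_\lambda$.

### 3.1 A pilot estimate

The following is a standard median-of-means argument.

**Lemma 5.** *There is a sorted estimator $\tilde\lambda\in[0,1]^d$ with $\mathbb E|\tilde\lambda-\lambda|_\infty\le C\rho$ on $\mathcal P_K$.*

*Proof.* If $n<2d$, take $\tilde\lambda=0$. Otherwise form $2d$ disjoint groups of $\lfloor n/(2d)\rfloor$ samples. Let $\mathcal N$ be a $1/4$-net of the unit sphere with at most $9^d$ points. For $x\in\mathcal N$, let $M(x)$ be a median of the group averages of $(x^\top X_i)^2$.

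Each average has variance at most $\sigma^2=4Kd/n$. Put $\Delta_0=\max_{x\in\mathcal N}|M(x)-x^\top\Sigma x|$. If a median errs by more than $t\sigma$, so do at least $d$ of the averages. By Chebyshev's inequality,
$$\mathbb P(\Delta_0>t\sigma)\le9^d\binom{2d}{d}t^{-2d}\le(36/t^2)^d .$$
Hence $\mathbb E\Delta_0\le12\sigma$.

Choose $0\preceq\tilde\Sigma\preceq I$ to minimize $\max_{x\in\mathcal N}|M(x)-x^\top\tilde\Sigma x|$. Then
$$\|\tilde\Sigma-\Sigma\|\le2\max_{x\in\mathcal N}|x^\top(\tilde\Sigma-\Sigma)x|\le4\Delta_0.$$
Let $\tilde\lambda$ be the spectrum of $\tilde\Sigma$ and apply Weyl's inequality. ∎

Let $c_0\in(0,1/2]$ be a small constant, chosen in Proposition 7. For $p<\infty$ put
$$q=\lceil p\rceil+1\le3p,\qquad L=\lfloor c_0\kappa/q\rfloor,\qquad k=qL.$$
If $\rho\le p/\kappa$, which includes $p=\infty$, or if $L=0$, then $\rho\le C\psi_p$ and the pilot suffices. So assume $p<\infty$ and $L\ge1$. We must achieve risk $Cp/\kappa$. By (1),
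$$1/L\le Cp/\kappa,\qquad k\le c_0\kappa\le2c_0\sqrt n\le\sqrt n.\tag{5}$$

### 3.2 A polynomial filter

We use the Jackson kernel
$$J(t)=\frac{\phi(t)^{2q}}{\int_{-\pi}^{\pi}\phi^{2q}},\qquad\phi(t)=\frac{\sin(Lt/2)}{L\sin(t/2)}.$$
It is an even trigonometric polynomial of degree $q(L-1)\le k-2$. Since $\phi(t)\ge1-L^2t^2/8$, we have $\phi^{2q}\ge1/2$ on $[-1/k,1/k]$. Therefore
$$0\le J(t)\le k\min\Big\{1,\Big(\frac{\pi}{L|t|}\Big)^{2q}\Big\},\qquad|t|\le\pi.\tag{6}$$
Let $Z$ have density $J$ on $[-\pi,\pi]$. Splitting the integral at $|t|=\pi/L$ and using $q\ge p+1$ gives
$$\mathbb E|Z|^p\le\Big(\frac\pi L\Big)^p\Big(1+\frac{2\pi q}{2q-p-1}\Big)\le8\Big(\frac\pi L\Big)^p.\tag{7}$$

For $y\in[-2,2]$ write $\theta=\theta(y)=\arccos(y/2)$. The random angle $\arccos\cos(\theta+Z)\in[0,\pi]$ is within $|Z|$ of $\theta$. Its distribution function at $\alpha\in[0,\pi]$ is
$$f_\alpha(y)=\int_{-\alpha}^{\alpha}J(t-\theta)\,dt .$$
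This is an even trigonometric polynomial in $\theta$, hence a polynomial in $y$ of degree at most $k-2$. On $(-2,2)$ it satisfies
$$0\le f_\alpha\le1,\qquad f_\alpha'(y)=\frac{J(\alpha-\theta)-J(\alpha+\theta)}{2\sin\theta}.\tag{8}$$

For a probability measure $\nu$ on $[0,1]$, define the filtered distribution function $F_\nu(\alpha)=\int f_\alpha\,d\nu$. Norms $\|\cdot\|_1$ of such functions are taken in $L^1[0,\pi]$.

**Lemma 6.** *For probability measures $\nu,\nu'$ on $[0,1]$,*
$$W_p(\nu,\nu')\le\frac CL+2\,W_\infty(\nu,\nu')^{1-1/p}\,\|F_\nu-F_{\nu'}\|_1^{1/p}.$$

*Proof.* On the line, $W_p$ is the $L^p$ distance between quantile functions. Let $a,a'$ be the quantile functions of the images of $\nu,\nu'$ under $\theta$. Let $\bar a,\bar a'$ be the quantile functions of $F_\nu,F_{\nu'}$.

By (7), both $a-\bar a$ and $a'-\bar a'$ have $L^p$ norm at most $8\pi/L$. Also $\int_0^1|\bar a-\bar a'|=\|F_\nu-F_{\nu'}\|_1$. Since $\theta$ is $1$-Lipschitz on $[0,1]$, we have $|a-a'|\le W_\infty(\nu,\nu')$ almost everywhere. Thus
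$$|a-a'|\le|a-\bar a|+|a'-\bar a'|+\min\{W_\infty(\nu,\nu'),\,|\bar a-\bar a'|\}.$$
Take $L^p$ norms, and use that the inverse of $\theta$ is $2$-Lipschitz. ∎

### 3.3 Estimating the filtered distribution function

Fix any integer $b$ with $k\le b\le n$. Form $b$ disjoint groups of $\lfloor n/b\rfloor$ samples, and let $A_j$ be the average of $X_iX_i^\top$ over group $j$. Define
$$\hat F(\alpha)=\frac1d\,U_{f_\alpha}(A_1,\dots,A_b),\qquad\tau=q\,d^{-1/4}.$$

**Proposition 7.** *If $c_0$ is small enough, then $\mathbb E\|\hat F-F_\mu\|_1\le C\rho\tau$.*

*Proof.* Each $A_j$ has variance at most $2Kb/n$. Put $s^2=2eK/n$, $V=sG$ and $M=\Sigma+V$. Lemma 3(a) gives
$$\mathbb E|\hat F(\alpha)-F_\mu(\alpha)|\le\frac sd\big(\mathbb E\|f'_\alpha(M)\|_F^2\big)^{1/2}.\tag{9}$$

*Localization.* We show that $f'_\alpha(M)$ is small unless $2\cos\alpha$ is near the spectrum of $\Sigma$. Put $z=2\cos\alpha+i/L$ and
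$$g_j(y)=(y-z)^jf_\alpha'(y),\qquad j=0,1,2.$$
These polynomials have degree at most $k$. For $|y|\le3/2$ we have $2\sin\theta\ge1$. Moreover $|y-z|\le2\operatorname{dist}(\alpha\pm\theta,2\pi\mathbb Z)+1/L$ for either sign. So (6) and (8) give
$$\max_{[-3/2,\,3/2]}|g_j|\le CkL^{-j}.$$

Since $\Sigma-z=(M-z)-V$,
$$B:=(\Sigma-z)f_\alpha'(M)(\Sigma-z)=g_2(M)-Vg_1(M)-g_1(M)V+Vg_0(M)V.$$
Apply Lemma 4 to each $g_j$. Using $(1+L\|V\|)^2\le(1+\|V\|)^{2L}$ and $2L\le k$, we get
$$\|B\|\le Ck\,(L^{-1}+\|V\|)^2(1+7\|V\|)^k\le CkL^{-2}(1+7\|V\|)^{2k}.$$

The matrix $R_\alpha=(\Sigma-z)^{-1}$ is deterministic, and
$$\|f'_\alpha(M)\|_F=\|R_\alpha BR_\alpha\|_F\le\|R_\alpha\|_F^2\,\|B\|.$$
Because $\theta(\lambda_i)\in[\pi/3,\pi/2]$, we have $|\lambda_i-2\cos\alpha|\ge|\alpha-\theta(\lambda_i)|/2$ for $\alpha\in[0,\pi]$. Hence
$$\int_0^\pi\|R_\alpha\|_F^2\,d\alpha=\sum_{i=1}^d\int_0^\pi\frac{d\alpha}{(\lambda_i-2\cos\alpha)^2+L^{-2}}\le2\pi dL.$$
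Integrating (9) over $\alpha$ and using $k=qL$ yields
$$\mathbb E\|\hat F-F_\mu\|_1\le Csq\,\big(\mathbb E(1+7s\|G\|)^{4k}\big)^{1/2}.$$

*The Gaussian moment.* Put $\chi=(\|G\|-3\sqrt d)_+$. Then
$$1+7s\|G\|\le(1+21s\sqrt d)\,e^{7s\chi}\le(1+u)^Ce^{7s\chi}.$$
By (5) we have $ks\le C$, so (2) gives $\mathbb Ee^{28ks\chi}\le C$. Also $s=\sqrt{2eK}\,u/\sqrt d$ and $u\le\rho(1+u)$. Therefore
$$\mathbb E\|\hat F-F_\mu\|_1\le C\rho q\,d^{-1/2}(1+u)^{C_1k},$$
where $C_1$ does not depend on $c_0$. If $c_0\le1/(4C_1)$, then $(1+u)^{C_1k}\le(1+u)^{\kappa/4}=(1+d)^{1/4}$. ∎

### 3.4 The estimator

For probability measures $\nu$ on $[0,1]$ define
$$\Psi(\nu)=\|\hat F-F_\nu\|_1+\tau\,W_\infty(\nu,\mu_{\tilde\lambda}).$$
Let $\hat\mu$ be any such measure satisfying
$$\Psi(\hat\mu)\le4\min_{\lambda'\in[0,1]^d}\Psi(\mu_{\lambda'})+\rho\tau.\tag{10}$$
A search over a fine finite grid of vectors $\lambda'$ gives a measurable choice. Let $\hat\lambda_i$ be the average of the quantile function of $\hat\mu$ over $((i-1)/d,\,i/d)$. Jensen's inequality gives $|\hat\lambda-\lambda|_p\le W_p(\hat\mu,\mu)$.

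By the triangle inequality and (10),
$$\|F_{\hat\mu}-F_\mu\|_1+\tau W_\infty(\hat\mu,\mu)\le\Psi(\hat\mu)+\Psi(\mu)\le5\Psi(\mu)+\rho\tau=:S.$$
Lemma 5 and Proposition 7 give $\mathbb ES\le C\rho\tau$. Independence of $\hat F$ and $\tilde\lambda$ is not needed. By Lemma 6 and $q^{1/p}\le C$,
$$\mathbb E|\hat\lambda-\lambda|_p\le\frac CL+2\tau^{1/p-1}\,\mathbb ES\le\frac CL+C\rho\,d^{-1/(4p)}.$$
Finally, $d^{-1/(4p)}\le8p/\log(1+d)$. By (1) and (5), both terms are at most $Cp/\kappa$. This proves the upper bound in Theorem 1. ∎

## 4. The lower bound

Constants in this section are absolute.

### 4.1 Paths that fix the lower moments

Let $r_1,\dots,r_m$ be positive integers with sum at most $d$. Let $x_1(t),\dots,x_m(t)\in[1/2,1]$ be $C^1$ functions of $t\in[0,1/2]$. Let $\Lambda_t$ be the $d\times d$ diagonal matrix containing $x_j(t)$ with multiplicity $r_j$, and zeros in the remaining places.

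Draw a Haar orthogonal matrix $O$, and then draw $n$ samples from $N(0,O\Lambda_tO^\top)$. Let $Q_t$ be the joint law of the samples.

**Proposition 8.** *Suppose that for each $t$, as rational functions of $z$,*
$$\sum_{j=1}^m\frac{r_j\dot x_j(t)}{z-x_j(t)}=\frac{a(t)}{\prod_{j=1}^m(z-x_j(t))}.\tag{11}$$
*Then*
$$\operatorname{TV}(Q_0,Q_{1/2})\le\sup_t|a(t)|\,\Big(\frac{(C(n+m))^m}{m!\prod_jr_j}\Big)^{1/2}.$$

Expanding (11) at $z=\infty$ shows that it holds exactly when $\operatorname{tr}\Lambda_t^l$ is constant in $t$ for every $l<m$.

*Proof.* Write the $n\times d$ data matrix as $\mathbf X=\mathbf Z\Lambda_t^{1/2}O^\top$, where $\mathbf Z$ has independent columns $\eta_1,\dots,\eta_d\sim N(0,I_n)$. Let $I_j$ be the set of positions of $x_j$ in $\Lambda_t$. The Gram matrix is
$$W_t=\mathbf X\mathbf X^\top=\sum_{j=1}^mx_j(t)\sum_{i\in I_j}\eta_i\eta_i^\top .$$
The $n\times d$ matrices with a given Gram matrix form a single orbit under right multiplication by orthogonal matrices. Given $W_t$, the matrix $\mathbf X$ is uniform on this orbit, whatever the value of $t$. So it suffices to compare the laws of $W_0$ and $W_{1/2}$.

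Fix an $n\times n$ matrix $\Theta\succ0$ with eigenvalues $\theta_1,\dots,\theta_n$. The Laplace transform of $W_t$ is
$$\Xi_t=\mathbb Ee^{-\operatorname{tr}(\Theta W_t)/2}=\prod_{l=1}^n\prod_{j=1}^m(1+x_j\theta_l)^{-r_j/2}.$$
Differentiate in $t$ and use (11) at $z=-1/\theta_l$. This gives
$$\partial_t\Xi_t=\frac{a(t)}2\,\Xi_t\sum_{l=1}^n\prod_{j=1}^m\frac{-\theta_l}{1+x_j\theta_l}.\tag{12}$$

Now define the following quantities, which do not depend on $t$:
$$A_j=\frac1{r_j}\sum_{i\in I_j}(\eta_i\eta_i^\top-I_n),\qquad U=U_m(A_1,\dots,A_m).$$
Tilt the law of $\mathbf Z$ by the density $e^{-\operatorname{tr}(\Theta W_t)/2}/\Xi_t$. The columns remain independent, and $\eta_i\sim N(0,(I+x_j\Theta)^{-1})$ for $i\in I_j$. So under the tilt the $A_j$ are independent, with means $-x_j\Theta(I+x_j\Theta)^{-1}$. These means commute, so every ordering in $U$ has the same tilted expectation. Hence
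$$\mathbb E\big[Ue^{-\operatorname{tr}(\Theta W_t)/2}\big]=\Xi_t\Big(\prod_jx_j\Big)\sum_{l=1}^n\prod_{j=1}^m\frac{-\theta_l}{1+x_j\theta_l}.\tag{13}$$

A finite signed measure on the positive semidefinite cone is determined by its Laplace transform. Comparing (12) with (13) and integrating in $t$, we conclude that for every Borel set $\mathcal B$,
$$\mathbb P(W_{1/2}\in\mathcal B)-\mathbb P(W_0\in\mathcal B)=\int_0^{1/2}\frac{a(t)}{2\prod_jx_j(t)}\,\mathbb E\big[U\,\mathbf 1\{W_t\in\mathcal B\}\big]\,dt.$$
Since $x_j\ge1/2$, the right side is at most $2^m\sup_t|a(t)|\,(\mathbb EU^2)^{1/2}$ in absolute value.

Under the original law, the $A_j$ are independent and centered, with variances at most $2/r_j$. Lemma 3(b) with $D=n$ completes the proof. ∎

### 4.2 Construction of the path

We first build a path on which one light particle moves a constant distance, while $h-1$ heavy particles move slightly to compensate. We then pull it back by a Chebyshev polynomial. The heavy particles are needed only for the dependence on $p$. For $p=1$ we will take $h=1$.

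**Lemma 9.** *Let $h\ge1$ and $N=50^h$. There are smooth functions $y_1,\dots,y_{h-1}:[0,1/2]\to(-1/2,0)$, distinct at every time, such that*
$$\frac1{Y-t}+N\sum_{i=1}^{h-1}\frac{\dot y_i}{Y-y_i}=\frac{\prod_{i=1}^{h-1}(t-y_i)}{(Y-t)\prod_{i=1}^{h-1}(Y-y_i)}\tag{14}$$
*as rational functions of $Y$.*

*Proof.* The case $h=1$ is trivial. For $h\ge2$, comparing residues shows that (14) is the system
$$N\dot y_i=-\prod_{j\ne i}\frac{t-y_j}{y_i-y_j},\qquad1\le i\le h-1.$$
Start from $y_i(0)=-i/(2h)$, and consider the box $|y_i-y_i(0)|\le1/(8h)$. In this box we have $y_i\in(-1/2,0)$, $|t-y_i|\le1$, and $|y_i-y_j|\ge|i-j|/(4h)$. So the vector field is smooth there, and
$$N|\dot y_i|\le\frac{(4h)^{h-2}}{(i-1)!\,(h-1-i)!}\le\frac{(8h)^{h-2}}{(h-2)!}\le8^{h-2}e^h\le\frac{25^h}{64}.$$
Thus $|\dot y_i|\le2^{-h}/64<1/(8h)$, and the solution stays in the box up to time $1/2$. ∎

Put $\bar u=\max(1,u)$ and choose
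$$m_0=\Big\lceil\frac{\log(4d)}{\log(e\bar u)}\Big\rceil,\qquad h=\Big\lceil\frac{\min(p,m_0)}{10}\Big\rceil,\qquad\ell=\Big\lceil\frac{m_0}h\Big\rceil,\qquad m=h\ell .$$
The ratio defining $m_0$ is at least $1$, and $\log(4d)\le2\log(1+d)$. Together with (1), this gives
$$m_0\le4\rho\kappa,\qquad m_0\le m\le2m_0\le16n,\qquad h\le p.\tag{15}$$

Also $m_0\le1+\log(4d)$, so $N=50^h\le Cd^{0.4}$. Hence $mN\le d$ once $d\ge d_0$, for an absolute constant $d_0$. Assume $d\ge d_0$ for now, and put
$$r=\Big\lfloor\frac d{mN}\Big\rfloor\ge\frac d{2mN}.$$

Let $T_\ell$ be the Chebyshev polynomial of degree $\ell$, and put $y_0(t)=t$. For each $i=0,\dots,h-1$, the equation $T_\ell(\xi)=y_i(t)$ has $\ell$ simple roots in $(-1,1)$. This gives $m$ smooth functions $\xi_j(t)$ that never meet.

For a parameter $w\in(0,1/4]$, set
$$x_j(t)=\tfrac34+w\,\xi_j(t).$$
Give multiplicity $r$ to the $\ell$ points arising from $i=0$, and multiplicity $rN$ to the others. The total multiplicity is at most $rNm\le d$.

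### 4.3 The endpoints are indistinguishable

Put $Y=T_\ell((z-3/4)/w)$. The product of $z-x_j$ over the $\ell$ points arising from $y_i$ equals $w^\ell2^{1-\ell}(Y-y_i)$.

The left side of (11) is $-\partial_t\log\prod_j(z-x_j)^{r_j}$, which is therefore $r$ times the left side of (14). So (11) holds with
$$a(t)=r\,(w^\ell2^{1-\ell})^h\prod_{i=1}^{h-1}(t-y_i),\qquad|a(t)|\le d\,w^m.$$

Since $N^\ell=50^m$, we have $\prod_jr_j=(rN)^mN^{-\ell}\ge(d/(100m))^m$. It follows that $m!\prod_jr_j\ge(d/(100e))^m$. Proposition 8 and $m\le16n$ now give
$$\operatorname{TV}(Q_0,Q_{1/2})\le d\,(C_2w/u)^m$$
for an absolute constant $C_2$, which we may take to be at least $2$.

Choose $w=\rho/(eC_2)$. Because $\rho/u=1/\bar u$ and $m\ge m_0$,
$$\operatorname{TV}(Q_0,Q_{1/2})\le d\,(e\bar u)^{-m}\le\tfrac14.\tag{16}$$

### 4.4 The endpoints are separated

Consider the $\ell$ roots of $T_\ell(\xi)=t$. Each is monotone in $t$, with speed
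$$|\dot\xi|=\frac1{|T_\ell'(\xi)|}\ge\frac{\sqrt{1-\xi^2}}\ell\ge\frac{1-\xi^2}\ell .$$
By Vieta's formulas, the sum of their squares is $t^2$ if $\ell=1$, is $1+t$ if $\ell=2$, and is $\ell/2$ if $\ell\ge3$. In all cases it is at most $3\ell/4$. So the speeds sum to at least $1/4$, and the average displacement of these roots over $[0,1/2]$ is at least $1/(8\ell)$.

Let $\lambda(t)$ be the sorted spectrum of $\Lambda_t$. The points never cross, so sorting matches each point at time $0$ with itself at time $1/2$. The roots above carry a fraction $r\ell/d\ge1/(2hN)\ge100^{-h}$ of the eigenvalues. By Jensen's inequality and (15),
$$|\lambda(1/2)-\lambda(0)|_p\ge100^{-h/p}\,\frac w{8\ell}\ge c\,\frac{\rho h}{m_0}\ge c'\rho\min\Big(1,\frac p{m_0}\Big)\ge c''\psi_p.\tag{17}$$

For any estimator, the triangle inequality gives Le Cam's bound
$$\mathbb E_{Q_0}|\hat\lambda-\lambda(0)|_p+\mathbb E_{Q_{1/2}}|\hat\lambda-\lambda(1/2)|_p\ge\big(1-\operatorname{TV}(Q_0,Q_{1/2})\big)\,|\lambda(1/2)-\lambda(0)|_p.$$
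Each term on the left is an average of risks over laws in $\mathcal G$. So (16) and (17) prove the lower bound when $d\ge d_0$.

For $d<d_0$, compare $\Sigma=(1-\varepsilon)I$ with $\Sigma=I$, where $\varepsilon=1/(2\sqrt{nd})$. The Kullback–Leibler divergence between the two sample laws is at most $nd\varepsilon^2/2=1/8$. By Pinsker's inequality, their total variation distance is at most $1/4$. The separation is $\varepsilon=u/(2d)\ge\psi_p/(2d_0)$, and Le Cam's bound applies again. This completes the proof of Theorem 1. ∎

## 5. Computation

We prove Theorem 2. Three objects must be computed: the pilot, the statistics $U_1,\dots,U_k$ that determine $\hat F$, and a measure satisfying (10).

**Pilot and moments when $n\le d$.** The pilot is $\tilde\lambda=0$. Take $b=k$, and note that $k\le\kappa\le\log_2(1+d)$.

For $I\subseteq\{1,\dots,k\}$, let $\Pi_I$ be the sum, over all orderings of $I$, of the product of the $A_i$ with $i\in I$. As in color coding [20], we have the recursion $\Pi_I=\sum_{i\in I}\Pi_{I\setminus\{i\}}A_i$. Since $U_j=\sum_{|I|=j}\operatorname{tr}\Pi_I/(k)_j$, all the $U_j$ are obtained from $O(k2^k)=O(d\log(1+d))$ matrix products.

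**Pilot and moments for Gaussian data when $n\ge d$.** The sample covariance has expected operator-norm error at most $Cu$ [18]. Its eigenvalues, clipped to $[0,1]$, therefore serve as the pilot.

Take $b=n$. Let $\zeta_i=2e^{\mathrm i\omega_i}$, where $\omega_i$ has density $(1+\cos\omega)/(2\pi)$ on $[-\pi,\pi]$, and let $\Gamma\sim\operatorname{Gamma}(n+1,1)$. Take all of these independent of each other and of the data. Put
$$M=\frac1\Gamma\sum_{i=1}^n\zeta_iX_iX_i^\top .$$
We have $\mathbb E\zeta_i=1$, $\mathbb E\zeta_i^j=0$ for $j\ge2$, and $\mathbb E\Gamma^{-j}=1/(n)_j$ for $j\le n$. Hence
$$\mathbb E[\operatorname{tr}M^j\mid X_1,\dots,X_n]=U_j,\qquad j\le k.$$

Replace each $U_j$ by the average of $\operatorname{Re}\operatorname{tr}M^j$ over the same $nd$ independent draws of $(\zeta,\Gamma)$. By Lemma 4 and (8), the mean square change in $\hat F(\alpha)$ is at most
$$\frac9{nd}\,\mathbb E(1+7\|M-\Sigma\|)^{2k}.\tag{18}$$

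To bound this, put $\gamma=n/\Gamma$ and $V=n^{-1}\sum_i\zeta_iX_iX_i^\top-\Sigma$. These are independent, and $M-\Sigma=(\gamma-1)\Sigma+\gamma V$. Therefore
$$1+7\|M-\Sigma\|\le(1+7|\gamma-1|)(1+7\|V\|)\le\max(\gamma,1/\gamma)^7e^{7\|V\|}.$$
The formula for Gamma moments gives $\mathbb E\gamma^{\pm j}\le e^{j^2/n}$ for integers $0\le j\le n/2$. Bernstein's inequality on a $1/4$-net [18], applied to the real and imaginary parts of $V$, gives
$$\mathbb P\big(\|V\|>C(u+t/\sqrt n)\big)\le4e^{-t},\qquad t\ge0.$$

By (1) and (5), we have $k\le2c_0\sqrt n$ and $ku\le2c_0\log(1+d)$. After decreasing $c_0$ if necessary, the expectation in (18) is thus at most $Ce^{Cku}\le Cd$. The added expected $L^1$ error is at most $C/\sqrt n\le C\rho\tau$, so Proposition 7 still holds.

**The fit.** The function $\hat F-F_\nu$ is an odd trigonometric polynomial in $\alpha$ of degree less than $k$, because the terms $\alpha/\pi$ cancel. By Bernstein's inequality in $L^1$, a Riemann sum with $O(k)$ equally spaced nodes approximates $\|\hat F-F_\nu\|_1$ within a factor $1\pm1/3$.

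By (6) and (8), each $f_\alpha$ is $k$-Lipschitz on $[0,1]$. Rounding a measure to a grid of mesh $1/\operatorname{poly}(n,d)$ therefore changes $\Psi$ by at most $\rho\tau/4$.

For measures $\nu$ on this grid, $W_\infty(\nu,\mu_{\tilde\lambda})$ equals the distance between some grid point and some $\tilde\lambda_i$. There are polynomially many such values $\Delta$. For each one, minimize the Riemann sum subject to $W_\infty(\nu,\mu_{\tilde\lambda})\le\Delta$. This is a linear program in a coupling of $\nu$ and $\mu_{\tilde\lambda}$. The solution with the smallest value of the Riemann sum plus $\tau\Delta$ satisfies (10). ∎
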